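\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\PS}{\operatorname{PS}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
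\newcommand{\fx}{\mathfrak{x}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}

\title[Klyachko models and an equivalence of categories]{Klyachko models for $GL(n,\R)$ and an equivalence of categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Klyachko linear forms with algebraic coefficients define an anti-equivalence between a Serre subcategory of representations of $GL(n,\R)$, cut out by one sign condition, and the category of all Klyachko modules of finite length. For the symplectic model this realizes the Jacquet--Langlands correspondence as an exact embedding of all Harish-Chandra modules of $GL(k,\HH)$ into the representations of $GL(2k,\R)$. The embedding preserves irreducibility and all Ext groups.
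\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G=G_n=GL(n,\R)$, $K=O(n)$ and $\fg=\gl(n,\C)$. A representation of $G$ will mean a Casselman--Wallach representation. The letter $F$ is reserved for finite dimensional algebraic representations. Fix a non-trivial unitary character $\psi$ of $\R$. For $n=r+2k$ set
\[
H=H_{r,2k}=\left\{\begin{pmatrix}h&0\\X&u\end{pmatrix}\right\},\qquad
\phi\begin{pmatrix}h&0\\X&u\end{pmatrix}=\psi(u_{2,1}+\dots+u_{r,r-1}).
\]
Here $u\in G_r$ is lower unitriangular, $X$ is arbitrary, and $h$ lies in the group $Sp(2k,\R)$ of the block diagonal form with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Up to conjugation these are the Klyachko pairs of \cite{GOSS}. A representation $\pi$ has a \emph{Klyachko model} of type $(r,2k)$ if $\Hom_H(\pi,\phi)\neq0$.

Over a finite field each irreducible representation has exactly one Klyachko model, and it occurs there once \cite{Kl}. In particular, the whole category of representations can be recovered from Klyachko linear forms. Over a $p$-adic field Heumos and Rallis \cite{HR} found irreducible representations with no such model. Later work has therefore concentrated on unitary representations. Existence for these is due to Offen--Sayag \cite{OS1} in the $p$-adic case and to Gourevitch--Offen--Sahi--Sayag \cite{GOSS} over $\R$ and $\C$. Results on uniqueness and disjointness are in \cite{OS2,AOS,AS}, and $p$-adic ladder representations are treated in \cite{MOS}.

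Our aim is to show that over $\R$ there is a categorical form of Klyachko's theorem, in which unitarity plays no role. A \emph{Klyachko module} of type $(r,2k)$ is a $\fg$-module on which the operators $Y+d\phi(Y)$, $Y\in\fh$, integrate to an algebraic action of $H_\C$. Let $\cK_{r,2k}$ be the category of those of finite length. For a representation $\pi$, let $\cP_{r,2k}(\pi)$ be the space of linear forms $f\circ T$, where $F$ is a representation of $H_\C$, $T\in\Hom_H(\pi,F\otimes\phi)$ is continuous and $f\in F^*$. This is a Klyachko module, and its $H_\C$-fixed vectors form the space $\Hom_H(\pi,\phi)$.

Choose a function $\epsilon:\C\to\{\pm1\}$ with $\epsilon(b+1)=-\epsilon(b)$, for instance $\epsilon(b)=(-1)^{\lfloor\re b\rfloor}$. Let $\omega_b$ be the character of $\R^\times$ with $\omega_b(x)=x^b$ for $x>0$ and $\omega_b(-1)=\epsilon(b)$. Thus $\omega_{b+1}(x)=x\omega_b(x)$. Put $\nu(x)=|x|$. We call the characters $\omega_b\nu^{1/2}$ \emph{positive} and the characters $\omega_b\nu^{-1/2}$ \emph{negative}. Each character of $\R^\times$ is of exactly one kind, and multiplication by $\sgn$ exchanges the two kinds.

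We call a representation $\pi$ of $G$ \emph{positive} if
\[
\Hom_G(\chi_1\times\dots\times\chi_n,\pi)\ne0\quad\Longrightarrow\quad\chi_1\text{ is positive}.
\]
Let $\cR^+_n$ be the category of positive representations. Let $\cR^+_{r,2k}$ consist of those for which every such sequence $(\chi_1,\dots,\chi_n)$ has exactly $k$ negative terms. Our main result is

\begin{introthm}\label{thm:A}
\begin{enumerate}
\item The category $\cR_n^+$ is closed under subquotients, extensions and tensor products with algebraic representations. It is the direct sum of the categories $\cR^+_{r,2k}$, $r+2k=n$.
\item The functor $\cP_{r,2k}$ is an exact anti-equivalence from $\cR^+_{r,2k}$ to $\cK_{r,2k}$. It vanishes on the other summands.
\item For $\pi\in\cR^+_{r,2k}$, the annihilators of $\pi$ and $\cP_{r,2k}(\pi)$ in $U(\fg)$ correspond under the antipode.
\end{enumerate}
\end{introthm}

For $r=0$ the category $\cK_{0,2k}$ is that of all Harish-Chandra modules of $G'=GL(k,\HH)$, because the maximal compact subgroup $K'=Sp(k)$ has complexification $H_\C$. Let $\cS(\pi)$ be the contragredient of $\cP_{0,2k}(\pi)$.

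\begin{introthm}\label{thm:B}
The functor $\cS$ is an equivalence from $\cR^+_{0,2k}$ to the category of Harish-Chandra modules of $GL(k,\HH)$. For $\pi,\pi'\in\cR^+_{0,2k}$ the following hold.
\begin{enumerate}
\item $\Hom_{Sp(2k,\R)}(\pi,F)\simeq\Hom_{Sp(k)}(\cS\pi,F)$ for every representation $F$ of $Sp(2k,\C)$.
\item $\Ext^i_{\fg,K}(\pi,\pi')\simeq\Ext^i_{\fg,K'}(\cS\pi,\cS\pi')$ for all $i\geq0$.
\item The characters satisfy $\Theta_\pi(g)=\Theta_{\cS\pi}(g')$ whenever $g\in G$ and $g'\in G'$ are regular semisimple with the same (reduced) characteristic polynomial.
\end{enumerate}
\end{introthm}

Part (3) says that, on Grothendieck groups, $\cS$ is the Jacquet--Langlands transfer. Badulescu and Renard \cite{BR} studied this transfer as a map of Grothendieck groups, and showed that it takes an irreducible unitary representation to zero or, up to sign, to an irreducible one. Theorem \ref{thm:B} lifts a section of it to an exact functor, defined at every infinitesimal character. Part (1) identifies all finite dimensional symplectic quotients of a positive representation with $K'$-types. In particular, the irreducible positive representations with a symplectic model correspond exactly to the irreducible spherical representations of $G'$. For one dimensional representations, part (2) is the classical fact that $U(2k)/O(2k)$ and $U(2k)/Sp(k)$ have the same Betti numbers.

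We do not determine which non-positive representations have a Klyachko model, and we do not treat $GL(n,\C)$. Many unitary representations, such as the discrete series of $G_2$, are not positive. Thus Theorem \ref{thm:A} does not contain the theorem of \cite{GOSS}.

The proof starts from representations induced from finite dimensional representations of the parabolic subgroup of type $(2^k,1^r)$. For positive inducing data, a parity count shows that no orbit of $H$ except the open one carries an equivariant distribution. This holds for all parameters and all coefficients, so the open orbit integrals have no poles. We then show that families of such representations are projective generators of $\cR^+_{r,2k}$, and that their images are injective cogenerators of $\cK_{r,2k}$. Comparing morphisms reduces to one elementary integral for $G_4$.

Several of the ideas come from earlier work. Regarding $H$-finite vectors as a module for another real form is the principle of Flensted-Jensen duality \cite{FJ}. In their study of Speh representations, Gourevitch--Sahi--Sayag \cite{GSS} exclude distributions by noting that a character is not algebraic, and construct them as leading Laurent coefficients. Producing projectives from a dominant one by tensor products follows Bernstein--Gelfand \cite{BG}.

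\section{Preliminaries}

\subsection{Notation}
Gothic letters denote complexified Lie algebras, $Z(\fg)$ is the center of $U(\fg)$, and $\delta_S=|\det\operatorname{Ad}|$ is the modular character of a group $S$. Induction is normalized and $\times$ denotes induction from block upper triangular subgroups. By the Casselman--Wallach theorem \cite[Ch.~11]{Wa} we pass freely between representations and their Harish-Chandra modules. Homology and Ext always refer to the latter. The contragredient of $\pi$ is $\pi^\vee$. The characters $x^m$, $m\in\Z$, of $\R^\times$ are called algebraic.

\subsection{Principal series}
For a sequence $\chi=(\chi_1,\dots,\chi_n)$ put $\PS(\chi)=\chi_1\times\dots\times\chi_n$. The \emph{exponent} of $\chi_i$ is the number $u_i$ with $\chi_i(x)=x^{u_i}$ for $x>0$. We call $\chi$ \emph{dominant} if $\re u_1>\dots>\re u_n$. Then $\PS(\chi)$ has a unique irreducible quotient $L(\chi)$, which is spherical if all $\chi_i$ are even. We use three standard facts.

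\begin{itemize}
\item[(L1)] Let $\chi$ be dominant and let $\Pi$ be a product of characters of $G_1$ and essentially square integrable representations of $G_2$. Then $L(\chi)$ occurs in $\Pi$ if and only if $\Pi=\PS(\chi')$ for a permutation $\chi'$ of $\chi$, and in this case it occurs once.
\end{itemize}
Indeed, the real Langlands exponent of $L(\chi)$ has the largest norm allowed by its infinitesimal character. A square integrable factor makes this norm strictly smaller. So does passing from a standard module to a constituent other than its Langlands quotient \cite[IV.4]{BW}.

\begin{itemize}
\item[(L2)] If $\chi,\chi'$ are dominant and all $\chi_i'/\chi_i$ are algebraic, then $L(\chi')$ occurs in $L(\chi)\otimes F$ for some $F$. This is the translation principle \cite[Ch.~7]{Vo}.
\item[(L3)] The representation $\chi_1\times\chi_2$ of $G_2$ is irreducible unless $\chi_1/\chi_2=x^m\sgn$ with $0\neq m\in\Z$. The representation $\chi\times(\eta\circ\det)$ of $G_3$ is irreducible unless $\chi/\eta=(\nu^{3/2}x^m)^{\pm1}$ with $m\in\Z_{\ge0}$ \cite{HL}. An irreducible product does not depend on the order of its factors.
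\end{itemize}

\subsection{Jacquet modules}
Let $LU$ be a standard parabolic subgroup of $G$ or $G'$, and let $\fa$ be the center of $\fl$.
\begin{itemize}
\item[(J1)] If a $\fg$-module $V$ has generalized infinitesimal character $\lambda\in\C^n$, then the infinitesimal characters of $\fl$ in $H_q(\fu,V)\otimes\delta_{LU}^{-1/2}$ are given by permutations of $\lambda$ \cite{CO}.
\item[(J2)] For a Harish-Chandra module $V$, each $H_q(\fu,V)$ is a Harish-Chandra module of $L$. For $q>0$, each of its generalized $\fa$-weights is a weight of $H_0(\fu,V)$ plus a non-empty sum of roots in $\fu$ \cite[\S2]{HS}.
\item[(J3)] Frobenius reciprocity extends to a spectral sequence \cite[\S6.3]{Vo}
\[
\Ext^p_{\fl,K\cap L}\big(H_q(\fu,V),\sigma\otimes\delta_{LU}^{1/2}\big)\Longrightarrow\Ext^{p+q}_{\fg,K}(V,\Ind_{LU}^G\sigma),
\]
and likewise for $G'$.
\item[(J4)] If $\fn$ is nilpotent and $V_1\subset V_2$ are finitely generated $U(\fn)$-modules, then $V_1\cap\fn^jV_2\subset\fn V_1$ for large $j$. This is the Artin--Rees lemma, see \cite[Ch.~4]{Wa}.
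\end{itemize}

\subsection{The representations $I(E)$}\label{ss:IE}
Fix $n=r+2k$. From now on $P=LU$ is the standard parabolic subgroup with $L=G_2^k\times G_1^r$. Then
\[
\fp+\fh=\fg,\qquad M:=P\cap H=SL(2,\R)^k.
\]
An irreducible finite dimensional representation of $P$ is \emph{positive} if it has the form
\begin{equation}\label{eq:E}
E=\bigotimes_{i=1}^k\big(F_i\otimes(\omega_{b_i}\circ\det)\big)\otimes\bigotimes_{i=k+1}^{k+r}\omega_{b_i}\nu^{1/2}.
\end{equation}
A finite dimensional representation $E$ of $P$ is positive if all its irreducible constituents are. Put
\[
I(E)=\Ind_P^GE,\qquad\check E=E^*\otimes\delta_P^{1/2}.
\]
For a representation $F$ of $G_\C$ we have $I(E)\otimes F=I(E\otimes F)$, and $E\otimes F$ is positive if $E$ is.

Suppose that $F_i$ has highest weight $(m,m')$. The $i$th factor of \eqref{eq:E} is then the quotient of $\omega_{b_i+m}\nu^{1/2}\times\omega_{b_i+m'}\nu^{-1/2}$ by an essentially square integrable representation. Let $\chi_E$ be the sequence formed by these $k$ pairs of characters and the last $r$ factors of \eqref{eq:E}. By (L1), for dominant $\chi$,
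\begin{equation}\label{eq:mult}
[I(E):L(\chi)]=\begin{cases}1&\text{if $\chi$ is a permutation of $\chi_E$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $\cD$ be the set of $a\in\C^{k+r}$ with $\epsilon(a_i)=1$ and $\re(a_i-a_{i+1})\ge2$ for all $i$. No difference $a_i-a_j$ is an odd integer. For $a\in\cD$, let $\sigma_a$ be the character \eqref{eq:E} with $b=a$ and all $F_i$ trivial. The sequence $\chi_{\sigma_a}$ is even and dominant, with exponents
\[
\lambda_a=(a_1+\tfrac12,a_1-\tfrac12,\dots,a_k+\tfrac12,a_k-\tfrac12,\ a_{k+1}+\tfrac12,\dots,a_{k+r}+\tfrac12).
\]
So $I(\sigma_a)$ has a unique irreducible quotient $L_a$, and $L_a$ is spherical. A \emph{permutation of $\sigma_a$} means its image under an element of $S_k\times S_r$.

Fix a real element $x_0\in\fa$ on which the roots in $\fu$ are positive. Since $\re\lambda_a$ is strictly decreasing, (J1) gives the following.
\begin{itemize}
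\item[(M)] Let $V$ have generalized infinitesimal character $-\lambda_a$. Then every generalized $\fa$-weight $\mu$ of $H_q(\fu,V)$ satisfies $\re\mu(x_0)\geq\re d\check\sigma_a(x_0)$. The part on which equality holds has the generalized $\fl$-infinitesimal character of $\check\sigma_a$.
\end{itemize}

Finally, let $R_j=\C[t_1,\dots,t_{k+r}]/(t_1,\dots,t_{k+r})^j$, with $\diag(g_i)\in L$ acting by $\prod|\det g_i|^{t_i}$. Put $E_{a,j}=\sigma_a\otimes R_j$. Since $\lambda_a$ is regular, $Z(\fg)$ acts on $I(E_{a,j})$ through a surjection onto $R_j$. For a pair $\alpha=(a,F)$, with $F$ a representation of $G_\C$, set
\[
N_{\alpha,j}=I(E_{a,j})\otimes F,\qquad h_\alpha(\pi)=\varinjlim_j\Hom_G(N_{\alpha,j},\pi).
\]
When $F$ is trivial we write $h_a$. Thus $h_\alpha(\pi)=h_a(\pi\otimes F^*)$.

\section{Positive representations}

In this section we construct projective generators for $\cR_n^+$.

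\subsection{Patterns}
Modulo algebraic characters, a character of $\R^\times$ is determined by its \emph{class}, which is its exponent in $\C/\Z$, and by its \emph{sign}, $+$ if it is positive and $-$ if it is negative. The \emph{pattern} of $\chi$ is the sequence of classes and signs of the $\chi_i$. Let $\Sigma(\pi)$ be the set of patterns of those $\chi$ for which $\Hom_G(\PS(\chi),\pi)\ne0$. By Casselman's subrepresentation theorem it is non-empty when $\pi\neq0$.

\begin{lemma}\label{lem:pattern}
\begin{enumerate}
\item $\Sigma(\pi)$ is the union of the sets $\Sigma(\tau)$ over the irreducible constituents $\tau$ of $\pi$. Also $\Sigma(\pi\otimes F)\subset\Sigma(\pi)$.
\item If $\sigma^\vee\otimes\delta_P^{1/2}$ is an irreducible constituent of $H_0(\fu,\pi^\vee)$, and $\sigma$ is a quotient of the principal series of $L$ induced from $\chi$, then the pattern of $\chi$ lies in $\Sigma(\pi)$.
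\item If $\chi$ is dominant and its pattern lies in $\Sigma(\pi)$, then $L(\chi)$ occurs in some $\pi\otimes F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be the upper triangular Borel subgroup and $\fn$ its nilradical. We have $\Hom_G(\PS(\chi),\pi)\ne0$ exactly when $\chi^{-1}\delta_B^{1/2}$ occurs in $H_0(\fn,\pi^\vee)$. For a Harish-Chandra module $V$, each character of the diagonal torus in $V/\fn^jV$ is an algebraic twist of one in $V/\fn V$. By (J4), the same holds for the characters in $H_0(\fn,V_1)$, for any subquotient $V_1$ of $V$. Together with right exactness of $H_0$ and a $B$-stable flag in $F$, this proves (1). The same argument for the group $L$ proves (2).

Let $\PS(\chi')\to\pi$ be non-zero and let $F$ have highest weight $\mu$. The space $H_0(\fn,\pi^\vee\otimes F^*)$ maps onto $H_0(\fn,\pi^\vee)\otimes\mu^{-1}$, so there is a non-zero map $\PS(\chi'\mu)\to\pi\otimes F$. For suitable $\mu$ the sequence $\chi'\mu$ is dominant, and then $L(\chi'\mu)$ occurs in $\pi\otimes F$. Now (3) follows from (L2).
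\end{proof}

Part (1) gives the closure properties in Theorem \ref{thm:A}(1), for $\cR_n^+$ and for each $\cR^+_{r,2k}$.

\begin{corollary}\label{cor:Ipos}
If $E$ is positive then $I(E)\in\cR^+_{r,2k}$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:pattern}(3) and \eqref{eq:mult}, an element of $\Sigma(I(E))$ is the pattern of a dominant permutation of some $\chi_{E'}$. It has $k$ negative terms, and each comes after its positive partner.
\end{proof}

\begin{lemma}\label{lem:moves}
Let $\pi\neq0$ be positive.
\begin{enumerate}
\item In any initial segment of a pattern in $\Sigma(\pi)$, each class has at least as many positive terms as negative ones.
\item For some $n=r+2k$ and some $a\in\cD$, the representation $L_a$ occurs in some $\pi\otimes F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that $\Sigma(\pi)$ is stable under exchanging two adjacent terms of different classes, and under the following moves on three adjacent terms of one class:
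\[
(+,+,-)\mapsto(+,-,+),\qquad(+,-,-)\mapsto(-,+,-).
\]
Given $d\in\Sigma(\pi)$, Lemma \ref{lem:pattern} shows that $\Sigma(L(\chi))\subset\Sigma(\pi)$ for every dominant $\chi$ of pattern $d$. An exchange does not change $\PS(\chi)$, by (L3). For a move, choose $\chi$ so that the adjacent terms $(+,-)$ involved are $(\eta\nu^{1/2},\eta\nu^{-1/2})$. Then $L(\chi)$ is a quotient of the product in which this pair is replaced by $\eta\circ\det$. The third character is $\eta\nu^{1/2}x^m$ for the first move and $\eta\nu^{-1/2}x^{-m}$ for the second, with $m>0$. Since $\nu^{1/2}x^m=\nu^{3/2}x^{m-1}\sgn$, (L3) allows us to move this character to the other side of $\eta\circ\det$. The claim follows.

Now take $d\in\Sigma(\pi)$, bring the terms of one class to the front, and apply moves to them for as long as possible. Each move shifts a minus sign to the left, so the process ends. The resulting sequence of signs begins with $+$ and contains neither $(+,+,-)$ nor $(+,-,-)$. Hence it consists of some pairs $(+,-)$ followed by some signs $+$. It satisfies (1), and so did the original sequence, as minus signs only moved to the left.

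Do this for every class, and then use exchanges to put all unpaired terms last. We obtain the pattern of $\chi_{\sigma_a}$ for some $a\in\cD$. Lemma \ref{lem:pattern}(3) gives (2).
\end{proof}

\subsection{Projective generators}

\begin{proposition}\label{prop:proj}
For positive $\pi$ and $i>0$ we have $\varinjlim_j\Ext^i_{\fg,K}(N_{\alpha,j},\pi)=0$. In particular, $h_\alpha$ is exact on $\cR_n^+$.
\end{proposition}

\begin{proof}
We may assume that $F$ is trivial and that $\pi$ is irreducible with infinitesimal character $\lambda_a$. Pass to contragredients and use (J3). It suffices to show that
\begin{equation}\label{eq:E2}
\varinjlim_j\Ext^p_{\fl,K\cap L}\big(H_q(\fu,\pi^\vee),\check E_{a,j}\big)=0\qquad\text{for }(p,q)\neq(0,0).
\end{equation}
Only the generalized $\fa$-weight of $\check\sigma_a$ contributes. By (M) and (J2), this weight does not occur for $q>0$.

Let $\sigma^\vee\otimes\delta_P^{1/2}$ be an irreducible constituent of this weight space for $q=0$. By (M), $\sigma$ has the infinitesimal character of $\sigma_a$. It can contribute to \eqref{eq:E2} only if it also has the central character of $\sigma_a$. In that case its $i$th factor, for $i\le k$, is $|\det|^{a_i}$, or $\sgn(\det)|\det|^{a_i}$, or the corresponding twist of the discrete series of weight two. The first is a quotient of a principal series with signs $(+,-)$. The other two are quotients of
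\[
\sgn\nu^{a_i+1/2}\times\sgn\nu^{a_i-1/2}\qquad\text{and}\qquad\nu^{a_i-1/2}\times\nu^{a_i+1/2}
\]
respectively, and both of these have signs $(-,+)$. By Lemma \ref{lem:pattern}(2), the first factor of either kind would contradict Lemma \ref{lem:moves}(1). Hence $\sigma=\sigma_a$.

The union of the spaces $R_j^*$ is the space $\C[\fa]$ of polynomials on $\fa$. By the polynomial Poincar\'e lemma, the contribution of $\sigma_a$ is
\[
H^p(\fl,K\cap L;\C[\fa])=H^p(\mathfrak{sl}_2^k,O(2)^k;\C).
\]
This vanishes for $p>0$, because $O(2)$ has no non-zero invariants in $\bigwedge^1$ or $\bigwedge^2$ of $\mathfrak{sl}_2/\mathfrak{so}_2$.
\end{proof}

\begin{corollary}\label{cor:gen}
We have $\cR_n^+=\bigoplus\cR^+_{r,2k}$. Every object of $\cR^+_{r,2k}$ is a quotient of a finite sum of representations $N_{\alpha,j}$ of type $(r,2k)$.
\end{corollary}

\begin{proof}
Clearly $h_a(L_a)\ne0$. By Lemma \ref{lem:moves}(2) and exactness, each irreducible positive $\pi$ has $h_\alpha(\pi)\neq0$ for some $\alpha$ of some type. By exactness and induction on the length, each positive $\pi$ is a quotient of a finite sum of $N_{\alpha,j}$ of various types. By Corollary \ref{cor:Ipos}, $\pi$ is then a sum of subrepresentations lying in the categories $\cR^+_{r,2k}$. These categories have no irreducible object in common, so the sum is direct.
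\end{proof}

\section{Klyachko forms on induced representations}

\subsection{The non-open orbits}
Call the index sets $\{1,2\},\dots,\{2k-1,2k\}$, $\{2k+1\},\dots,\{n\}$ \emph{blocks}, and let $\beta(p)$ be the number of the block containing $p$. In the next lemma, $P$ has type $(r,2k)$ while $(H',\phi')$ is the Klyachko pair of an arbitrary type $(r',2k')$.

\begin{lemma}\label{lem:orbits}
Let $E$ be positive, $F$ a representation of $H'_\C$, and $T\in\Hom_{H'}(I(E),F\otimes\phi')$. If $H'\neq H$, or if $H'=H$ and the distribution $T$ vanishes on $PH$, then $T=0$.
\end{lemma}

\begin{proof}
Each double coset in $P\backslash G/H'$ contains a permutation matrix $w$. This follows from the Bruhat decomposition and its analogue for alternating forms \cite{JR}. The group $wH'w^{-1}$ divides $\{1,\dots,n\}$ into $k'$ pairs, which we call \emph{arcs}, and an ordered list $p_1,\dots,p_{r'}$. Its Lie algebra is spanned by the symplectic algebra in which the arcs are hyperbolic planes, and by the matrix units $e_{p_sq}$, where $q$ lies in an arc or $q=p_t$ with $t>s$. The character is non-trivial on each $e_{p_sp_{s+1}}$.

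Suppose that $T\ne0$, and let $PwH'$ be open in its support. Put $S=P\cap wH'w^{-1}$. By Bruhat's theory \cite{Br}, for some $l\ge0$ there is a non-zero $S$-map
\begin{equation}\label{eq:bruhat}
E\otimes\delta_P^{1/2}\delta_S^{-1}\otimes\operatorname{Sym}^l(\mathcal N^*)\longrightarrow F\otimes\phi'.
\end{equation}
Here $\mathcal N$ is the normal space, an algebraic representation of $S$, and $F\otimes\phi'$ is transported by $w$.

If $\beta(p_s)\le\beta(p_{s+1})$, the root subgroup of $e_{p_sp_{s+1}}$ lies in $S$. It acts unipotently on every factor of \eqref{eq:bruhat} except $\phi'$, which is impossible. So $\beta(p_1)>\dots>\beta(p_{r'})$. If each arc lies in a block, it follows that the arcs are the blocks of size two and that $p_s=n+1-s$. Then $H'=H$ and $PwH=PH$, contrary to our assumption.

Hence there is an arc $\{i,j\}$ with $I=\beta(i)<J=\beta(j)$. Choose it with $J$ minimal, and then with $I$ minimal. Let $\gamma(t)\in S$ be diagonal, with entries $t$ at $i$, $t^{-1}$ at $j$ and $1$ elsewhere. Let $\Omega$ be the union of the blocks $I+1,\dots,J$, and write $\delta_S(\gamma(t))=|t|^c$. We claim that
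\begin{equation}\label{eq:parity}
c\equiv|\Omega|-1\pmod2.
\end{equation}

The Lie algebra of $wH'w^{-1}$ has a basis of matrix units and signed sums of two matrix units, with disjoint supports. Modulo $2$, the number $c$ counts the basis elements in $\fp$ on which $\gamma$ has odd weight.

An index $p=p_s$ gives two elements of odd weight, $e_{pi}$ and $e_{pj}$. An odd number of them lies in $\fp$ exactly when $p\in\Omega$.

Another arc $\{p,q\}$, with $C=\beta(p)\le D=\beta(q)$, gives four. One of them, $e_{qi}\pm e_{jp}$, never lies in $\fp$. For the others,
\begin{align*}
e_{ip}\pm e_{qj}\in\fp&\iff I\le C\text{ and }D\le J,\\
e_{iq}\pm e_{pj}\in\fp&\iff I\le D\text{ and }C\le J,\\
e_{pi}\pm e_{jq}\in\fp&\iff C\le I\text{ and }J\le D.
\end{align*}
If $C=D$, an even number of these conditions holds. If $C<D$, then $D\ge J$ by the choice of $J$. For $D=J$ we have $C\geq I$, and the number is odd exactly when $C=I$. For $D>J$ it is odd exactly when $I<C\le J$. In every case it is congruent to $|\{p,q\}\cap\Omega|$. Summing over all indices other than $i,j$ gives \eqref{eq:parity}.

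Let $e(p)$ be the last index in the block of $p$. On a torus constituent of $E\otimes\delta_P^{1/2}$, the $p$th diagonal entry acts by a character $\omega_b\nu^{n/2+1-e(p)}$; this holds for blocks of both sizes. Since $e(j)-e(i)=|\Omega|$, the existence of \eqref{eq:bruhat} forces some character
\[
\omega_b\,\omega_{b'}^{-1}\,\nu^{|\Omega|-c}
\]
to be algebraic. Then $b-b'\in\Z$, so $\omega_b\omega_{b'}^{-1}$ is algebraic. But $|\Omega|-c$ is odd, and an odd power of $\nu$ is not algebraic. This is a contradiction.
\end{proof}

\subsection{The open orbit}

\begin{proposition}\label{prop:open}
For positive $E$ and every representation $F$ of $H_\C$, restriction to the open orbit is a bijection
\[
\Hom_H(I(E),F\otimes\phi)\longrightarrow\Hom_M(E,F).
\]
\end{proposition}

\begin{proof}
An equivariant distribution on $PH$ is given by the smooth function
\[
\xi_A(ph)=\delta_P^{1/2}(p)\,\phi(h)^{-1}F(h)^{-1}A\,E(p)^{-1}
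\]
for a unique $A\in\Hom_M(E,F)$. This defines the map, and it is injective by Lemma \ref{lem:orbits}.

The variety $P_\C H_\C=(P_\C\times H_\C)/M_\C$ is affine. Its complement in $G_\C$ is therefore the zero set of a polynomial $\Delta_0$, which is semi-invariant under $P_\C$ and invariant under $H_\C$. The real points of $P_\C H_\C$ form $PH$, because $SL_2$ has trivial first Galois cohomology. Put $\Delta=|\Delta_0|^2$ on $G$.

Each entry of $\xi_A$ is a finite sum of products of functions of the forms
\[
f,\qquad e^{if},\qquad|f_1|^s,\qquad\sgn f_1,\qquad\log|f_1|,
\]
where $f$ and $f_1^{\pm1}$ are regular on $P_\C H_\C$ and real on $PH$. These functions generate holonomic modules, and each of their derivatives is locally bounded on $G$ by a power of $\Delta^{-1}$. So $\Delta^t\xi_A$, extended by zero, is as differentiable as we wish for $\re t\gg0$. By Bernstein's functional equation \cite{Be} it continues meromorphically in $t$ as a distribution on $G$.

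The leading Laurent coefficient at $t=0$ has the same equivariance under $P\times H$ as $\xi_A$. It thus lies in $\Hom_H(I(E),F\otimes\phi)$. On $PH$ the family is entire. If there were a pole, this coefficient would vanish on $PH$, which Lemma \ref{lem:orbits} excludes. So the family is regular at $0$, and its value there extends $\xi_A$.
\end{proof}

From now on write $\cP=\cP_{r,2k}$. This functor takes right exact sequences to left exact ones, and $\cP(\pi\otimes F)=\cP(\pi)\otimes F^*$ for representations $F$ of $G_\C$. Let $C(E)$ be the largest Klyachko submodule of the coinduced module $\Hom_{\fp}(U(\fg),\check E)$. For every Klyachko module $V$,
\begin{equation}\label{eq:frob}
\Hom_\fg(V,C(E))=\Hom_\fp(V,\check E).
\end{equation}
Since $U(\fg)=U(\fp)\otimes_{U(\fm)}U(\fh)$, we also have
\begin{equation}\label{eq:types}
\Hom_{H_\C}(F^*,C(E))=\Hom_M(E,F).
\end{equation}
In particular, $C$ is an exact functor.

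\begin{corollary}\label{cor:PI}
For positive $E$ there is a natural isomorphism $\cP(I(E))\simeq C(E)$.
\end{corollary}

\begin{proof}
An element of $\cP(I(E))$ is a smooth $\check E$-valued function on $PH$. Evaluation at the identity and \eqref{eq:frob} give a $\fg$-map to $C(E)$. By Proposition \ref{prop:open} and \eqref{eq:types}, it is bijective on $\Hom_{H_\C}(F^*,\cdot)$ for all $F$.
\end{proof}

\subsection{Intertwining operators}
For a positive character $E$ of $P$, let $\ell_E$ span the line $\Hom_H(I(E),\phi)$.

\begin{lemma}\label{lem:inter}
Let $a\in\cD$ and let $E$ be a permutation of $\sigma_a$. There is a map $T:I(\sigma_a)\to I(E)$ with $\ell_E\circ T\ne0$.
\end{lemma}

\begin{proof}
By (L3), permuting the last $r$ characters does not change the induced representation. A permutation of the first $k$ is a succession of exchanges of adjacent factors $|\det|^b$, $|\det|^{b'}$ with $\re(b-b')\geq2$ and $b-b'$ not an odd integer. As the forms $\ell_E$ are unique up to scalars, it suffices to treat one exchange.

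Consider the representations
\[
\tau=|\det|^b\times|\det|^{b'},\qquad\tau'=|\det|^{b'}\times|\det|^b
\]
of $G_4$. The unique irreducible quotient of $\tau$ is spherical. By duality, so is the unique irreducible subrepresentation of $\tau'$. They have the same infinitesimal character, so there is a map $T_0:\tau\to\tau'$ whose image contains the spherical vector $v$ with $v|_{O(4)}=1$.

Let $y(g)$ be the symplectic product of the last two rows of $g\in G_4$. The $Sp(4,\R)$-invariant form $\ell$ on $\tau'$ is the value at $s=b'-b-2$ of the continuation of
\[
f\mapsto\int_{O(4)}|y(g)|^sf(g)\,dg .
\]
Indeed, $y$ is a submersion along its zero set, so the only poles are at negative odd integers. For a fixed third row, $y$ is a coordinate of the fourth row on a unit two-sphere. It is therefore uniformly distributed on $[-1,1]$, and
\[
\ell(v)=\frac1{s+1}\neq0.
\]
Thus $\ell\circ T_0\neq0$.

Let $Q\supset P$ be the parabolic subgroup in which the two blocks are merged. Let $T$ be induced from $T_0$ along $Q$, and let $I(E')$ be its target. For a representation $\sigma$ of the Levi factor of $Q$, restriction to the open set $QH$ and Frobenius reciprocity give a map
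\[
\Hom_H(\Ind_Q^G\sigma,\phi)\to\Hom_{Q\cap H}(\sigma,\C),\qquad Q\cap H=Sp(4,\R)\times SL(2,\R)^{k-2},
\]
which is natural in $\sigma$. The form $\ell_{E'}$ is non-zero on $PH\subset QH$, so its image is a non-zero multiple of $\ell$. The image of $\ell_{E'}\circ T$ is the same multiple of $\ell\circ T_0$, which is non-zero.
\end{proof}

\section{Klyachko modules}

Let $\widetilde\cK$ be the category of Klyachko modules of type $(r,2k)$ that are killed by an ideal of finite codimension in $Z(\fg)$. It is abelian and stable under tensor products with representations of $G_\C$. It contains $\cK_{r,2k}$ and all modules $\cP(\pi)$. For $V\in\widetilde\cK$ set
\[
h'_\alpha(V)=\varinjlim_j\Hom_\fg(V,\cP(N_{\alpha,j})).
\]
As before, $h'_\alpha(V)=h'_a(V\otimes F)$ for $\alpha=(a,F)$.

\begin{proposition}\label{prop:inj}
The functors $h'_\alpha$ are exact on $\widetilde\cK$. If $V\ne0$, then $h'_\alpha(V)\neq0$ for some $\alpha$.
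\end{proposition}

\begin{proof}
First we show that a finitely generated $V\in\widetilde\cK$ is finitely generated over $U(\fu)$. Identify $\fg^*$ with $\fg$ by the trace form. The associated variety of $V$ consists of nilpotent elements of $\fh^\perp$. Suppose that such an element lies in $\fu^\perp=\fp$. Its $\fl$-component is nilpotent and orthogonal to $\fm=[\fl,\fl]$, hence zero. So the element lies in $\fu\cap\fh^\perp=(\fp+\fh)^\perp=0$. The assertion now follows from the graded Nakayama lemma.

By Corollary \ref{cor:PI} and \eqref{eq:frob}, $h'_a(V)$ is dual to the generalized $\check\sigma_a$-weight space $\Lambda(V)$ of $(V/\fu V)^{\fm}$. The functor $\Lambda$ is right exact and commutes with direct limits. By (J1), it only sees the summand with generalized infinitesimal character $-\lambda_a$. To prove left exactness, it therefore suffices to consider finitely generated modules $V_1\subset V_2$ with this generalized infinitesimal character. By (M), the weight $\check\sigma_a$ does not occur in $\fu V_i/\fu^jV_i$. By (J4), for large $j$,
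\[
\fu^jV_1\subset V_1\cap\fu^jV_2\subset\fu V_1.
\]
So the injection $V_1/(V_1\cap\fu^jV_2)\to V_2/\fu^jV_2$ induces an injection $\Lambda(V_1)\to\Lambda(V_2)$.

For the last assertion we may assume, by exactness, that $V$ is finitely generated. Beilinson and Bernstein \cite{BB} proved that a non-zero finitely generated $\fg$-module has non-zero coinvariants for the nilradical of a generic Borel subalgebra. The set of Borel subalgebras with this property is stable under $H_\C$. The upper triangular one lies in the open $H_\C$-orbit, because $\mathfrak b+\fh=\fp+\fh=\fg$. Hence $V/\fu V\neq0$.

This finite dimensional $\fl$-module has a quotient $\check E$, with $E$ as in \eqref{eq:E}. Choose rapidly decreasing integers $m_i$ such that $a=(b_i+m_i)$ lies in $\cD$. There is an irreducible representation $F$ of $G_\C$ with
\[
F^{\fu}=\bigotimes_{i\le k}(F_i^*\otimes{\det}^{m_i})\otimes\bigotimes_{i>k}x^{m_i}.
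\]
Then $\sigma_a$ is a summand of $E\otimes F^\fu$. Thus $V\otimes F^*$ maps onto $\check\sigma_a$ as a $\fp$-module, and $h'_a(V\otimes F^*)\neq0$.
\end{proof}

\begin{lemma}\label{lem:bound}
Let $E$ be irreducible and positive. The space $\Hom_\fg(C(E),C(\sigma_a))$ has dimension at most one. It is zero unless $E$ is a permutation of $\sigma_a$.
\end{lemma}

\begin{proof}
Let $f$ be a non-zero element, with image $V$. Comparing infinitesimal characters, we see that the exponents of $\chi_E$ are the entries of $\lambda_a$. Let $U_H$ be the unipotent radical of $H_\C$, let $\fx$ be the lower left $r\times2k$ block of $\fg$, and put $z=\diag(0_{2k},I_r)$. Then $\operatorname{ad}z=1$ on $\fx$.

An element of $C(E)^\fx$ is determined by its restriction to $U(\gl_{2k}\oplus\gl_r)$. So $z$ acts on $C(E)^\fx$ by the scalar $\mu_E=d\check E(z)$. Since $\fx$ acts locally nilpotently, $z$ acts locally finitely on $C(E)$ with eigenvalues in $\mu_E-\Z_{\ge0}$, and the generalized eigenspace for $\mu_E$ is $C(E)^\fx$. As $V^\fx\neq0$, we get $\mu_{\sigma_a}\in\mu_E-\Z_{\geq0}$.

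On the other hand, $-\mu_E$ is a constant plus the sum of the last $r$ exponents of $\chi_E$. The last $r$ entries of $\lambda_a$ are those with the smallest real parts. Hence $\mu_E=\mu_{\sigma_a}$, and the last $r$ factors of $E$ are a permutation of those of $\sigma_a$. It also follows that $f$ maps $C(E)^\fx$ onto $V^\fx$.

Taking Whittaker vectors is exact on $\gl_r$-modules on which a maximal nilpotent subalgebra, shifted by a non-degenerate character, acts locally nilpotently \cite{Ko2,Sk}. So $f$ maps $C(E)^{U_H}$ onto $V^{U_H}$, which is non-zero because $U_H$ is unipotent.

Restriction to $U(\gl_{2k})$ embeds $C(\sigma_a)^{U_H}$ in the Harish-Chandra module of a spherical principal series of $GL(k,\HH)$. Up to a twist, its parameter is $(-a_1,\dots,-a_k)$. The spherical vector is cyclic in the dual principal series \cite{Ko1}, so every non-zero submodule contains a spherical vector. Thus $V^{H_\C}\neq0$. Since $Sp(2k,\C)$ is reductive, $f$ is non-zero on $C(E)^{H_\C}$.

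By \eqref{eq:types}, $C(E)^{H_\C}$ is zero unless $E$ is a character, in which case it is a line. This gives the bound on the dimension. Finally, if $E$ is a character, the multisets $\{b_i\pm\frac12\}_{i\le k}$ and $\{a_i\pm\frac12\}_{i\le k}$ agree. So $(b_1,\dots,b_k)$ is a permutation of $(a_1,\dots,a_k)$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}

Part (1) was proved in Lemma \ref{lem:pattern} and Corollary \ref{cor:gen}. The vanishing statement in (2) follows from Corollary \ref{cor:gen} and Lemma \ref{lem:orbits}. The remaining assertions rest on the following comparison.

\begin{proposition}\label{prop:compare}
For $\pi\in\cR^+_{r,2k}$, the map $h_\alpha(\pi)\to h'_\alpha(\cP\pi)$ induced by $\cP$ is bijective.
\end{proposition}

\begin{proof}
Replacing $\pi$ by $\pi\otimes F^*$, we may take $F$ trivial. By Propositions \ref{prop:proj} and \ref{prop:inj}, both sides are right exact in $\pi$. By Corollary \ref{cor:gen} we may therefore assume that $\pi=I(E)$ with $E$ positive. Both sides are then exact in $E$, by Corollary \ref{cor:PI}, so we may take $E$ irreducible.

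Now $I(E)$ and $C(E)$ have infinitesimal characters. Since $Z(\fg)$ maps onto $R_j$, the map in question is
\[
\Hom_G(I(\sigma_a),I(E))\longrightarrow\Hom_\fg(C(E),C(\sigma_a)).
\]
The source has dimension at most $[I(E):L_a]$. By \eqref{eq:mult} this is at most one, and it is zero unless $\chi_E$ is a permutation of $\chi_{\sigma_a}$. In that case each negative term $\nu^{a_i-1/2}$ is paired in $\chi_E$ with a positive term $\nu^{a_j+1/2}$ of larger real exponent. Thus $j\le i$, and so $j=i$ by induction on $i$. Hence $E$ is a permutation of $\sigma_a$.

By Lemma \ref{lem:bound}, the target is also at most one dimensional, and zero unless $E$ is a permutation of $\sigma_a$. When $E$ is such a permutation, the map is non-zero by Lemma \ref{lem:inter}.
\end{proof}

\emph{Exactness and faithfulness.} Let $\pi_1\subset\pi_2$. By Proposition \ref{prop:compare} and the exactness of $h_\alpha$ and $h'_\alpha$, every $h'_\alpha$ kills the cokernel of $\cP\pi_2\to\cP\pi_1$. This cokernel is zero by Proposition \ref{prop:inj}. So $\cP$ is exact. If $\pi\neq0$ then some $h_\alpha(\pi)$ is non-zero, and hence $\cP\pi\ne0$. So $\cP$ is faithful.

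\emph{Fullness.} Let $f:\cP\pi_2\to\cP\pi_1$. Choose a surjection $q:N\to\pi_1$, where $N$ is a finite sum of representations $N_{\alpha,j}$. After increasing the indices $j$, Proposition \ref{prop:compare} gives $g:N\to\pi_2$ with $\cP(g)=\cP(q)f$. The restriction of $g$ to $\ker q$ is killed by $\cP$, and so is zero. Thus $g=\bar gq$. Since $\cP(q)$ is injective, $f=\cP(\bar g)$.

\emph{Finite length.} Let $\pi$ be irreducible and let $V\subsetneq\cP\pi$ be a submodule. By Proposition \ref{prop:inj} there is a non-zero map $\cP\pi\to\cP N_{\alpha,j}$ that kills $V$. It equals $\cP(g)$ for some non-zero $g:N_{\alpha,j}\to\pi$. Then $g$ is surjective, $\cP(g)$ is injective, and $V=0$. So $\cP\pi$ is irreducible. By exactness, $\cP$ takes values in $\cK_{r,2k}$.

\emph{Essential surjectivity.} Let $V\in\cK_{r,2k}$. By Proposition \ref{prop:inj}, each non-zero submodule of $V$ has non-zero image under some map $V\to\cP N_{\alpha,j}$. As $V$ has finite length, it embeds in $\cP N^0$ for some $N^0\in\cR^+_{r,2k}$. The same applies to the cokernel, so $V$ is the kernel of a map $\cP N^0\to\cP N^1$. This map is $\cP(g)$ for some $g:N^1\to N^0$, and $V\simeq\cP(\operatorname{coker}g)$. This proves (2).

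For (3), let $W\subset U(\fg)$ be a finite dimensional subspace stable under the adjoint action. The action map $W\otimes\pi\to\pi$ is a morphism in $\cR^+_{r,2k}$. Its image under $\cP$ vanishes exactly when the antipode of $W$ kills $\cP\pi$. Every two-sided ideal is a union of such subspaces, so (3) follows from faithfulness. \qed

\section{Proof of Theorem \ref{thm:B}}

Let $r=0$. The equivalence follows from Theorem \ref{thm:A}, and (1) follows from the definition of $\cS$.

Realize $G'$ as the real form of $GL(2k,\C)$ with $K'=H_\C\cap U(2k)$. It has a minimal parabolic subgroup $P'$ with complexification $P_\C$ and Levi factor $L'=(\HH^\times)^k$. The Lie algebra action on a positive $E$ integrates to $P'$. Let $I'(E)$ be the Harish-Chandra module of $\Ind_{P'}^{G'}E$. By \eqref{eq:frob} and Frobenius reciprocity, $C(E)=I'(E^*)$. So Corollary \ref{cor:PI} becomes
\begin{equation}\label{eq:SI}
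\cS(I(E))\simeq I'(E).
\end{equation}

For every Harish-Chandra module $V$ of $G'$ and every $i>0$ we have
\[
\varinjlim_j\Ext^i_{\fg,K'}(\cS N_{\alpha,j},V)=0.
\]
This is proved in the same way as Proposition \ref{prop:proj}, and no condition on $V$ is needed. Indeed, an irreducible representation of $L'$ is determined by its infinitesimal character, and the derived group of $L'$ is compact.

Fix $\pi'$. Both $\Ext^*_{\fg,K}(\cdot,\pi')$ and $\Ext^*_{\fg,K'}(\cS(\cdot),\cS\pi')$ are contravariant $\delta$-functors on $\cR^+_{0,2k}$, with finite dimensional values. They are effaceable in positive degrees, by Corollary \ref{cor:gen} and the two vanishing statements. Hence both are universal. They agree in degree zero, and (2) follows.

The standard modules of $G'$ are among the $I'(E)$. By \eqref{eq:SI}, the representations $I(E)$ with $E$ irreducible therefore span the Grothendieck group of $\cR^+_{0,2k}$, and it suffices to prove (3) for them. Matching elements $g$ and $g'$ are conjugate to one element $t$ of the torus $(\C^\times)^k$, which lies in both $L$ and $L'$. In either group, the formula for an induced character gives
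\[
\sum_{w\in S_k}\frac{|\det(1-\operatorname{Ad}(wt))_{\fl/\mathfrak t}|^{1/2}}{|\det(1-\operatorname{Ad}(t))_{\fg/\mathfrak t}|^{1/2}}\operatorname{tr}E(wt).
\]
The torus is connected, so $\operatorname{tr}E(wt)$ depends only on the action of $\fl$. The two sums agree, which proves (3). \qed

\end{document}
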